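\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ii}{\mathbf i}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{\bf Asymptotics of Kashaev invariants and twisted polyhedral links}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Kashaev's volume conjecture for all sufficiently twisted links over a diagram whose circle packing satisfies an explicit inequality between neighboring curvatures. Every prime link projection yields such a diagram once each crossing is replaced by three parallel twist regions. In particular, we obtain hyperbolic knots that satisfy the conjecture and are built on an arbitrary basic polyhedron of Conway. The proof rests on a state sum over the angles of a circle pattern, and on a formula for the resolvent of the Casimir operator in terms of the double sine function.
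\end{abstract}

\tableofcontents

\section{Introduction}

The volume conjecture of Kashaev \cite{K2} and Murakami--Murakami \cite{MM} predicts that the hyperbolic volume of a link complement is the growth rate of a sequence of quantum invariants. It is the model for the conjecture of Chen and Yang \cite{CY}, and for the decay of the state integrals of Liu, Ming, Sun, Wu and Yang \cite{LMSWY}. Much of the recent progress starts from a single tetrahedron. The $b$-$6j$ symbol, an integral of a product of double sine functions, detects the volume of a truncated hyperideal tetrahedron, hyperbolic or anti-de Sitter \cite{LMSWY2}. Its reflection symmetry, and a finite version of it, were used in \cite{MWYY,MWY} to cancel a large Fourier coefficient that obstructs the saddle point method. These two papers and that of Shen \cite{Sh} prove the Chen--Yang conjecture for manifolds with a one-edge triangulation and for long Dehn fillings of fundamental shadow links, all of which are assembled from tetrahedral blocks.

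A knot diagram leads instead to ideal polyhedra of arbitrary combinatorial type. In this paper we show how the double sine function detects the volumes of such polyhedra, and we deduce Kashaev's original conjecture for a class of knots and links whose diagrams have no restriction on their underlying polyhedron.

\subsection{Definitions and known results}

Throughout, $N\geqslant 2$ and $h=\pi/N$. Cut a link $L\subset S^3$ open to a $(1,1)$-tangle, and color every component by the Jones--Wenzl projector on $N-1$ strands. In the Kauffman bracket calculus at $A=e^{\ii h/2}$, the result is a scalar multiple of the projector. By \cite{MM}, this scalar and the Kashaev invariant $\langle L\rangle_N$ of \cite{K1} have the same modulus.

\begin{conjecture}[\cite{K2}]\label{conj}
For a hyperbolic link $L$,
$$\lim_{N\to\infty}\frac{2\pi}{N}\log|\langle L\rangle_N|=\Vol(S^3\setminus L).$$
\end{conjecture}

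The conjecture is known for the hyperbolic knots with at most seven crossings \cite{O1,OY,O2}, and has been studied for twist knots \cite{CZ} and double twist knots \cite{JM}. It is also known for some octahedral links, such as the Borromean rings \cite{GL} and the augmented links of \cite{vdV}. To the best of our knowledge, every hyperbolic knot for which a proof has appeared is a two-bridge knot.

\begin{definition}[Twist diagrams]
A \emph{twist diagram} $D$ is a connected $4$-valent graph on the sphere, with $t\geqslant2$ vertices, in which two opposite corners at each vertex are called \emph{ends} and the other two are called \emph{sides}. For $\boldsymbol n=(n_1,\dots,n_t)\in\mathbb Z^t$, the link $L(D,\boldsymbol n)$ is obtained by replacing the $i$-th vertex with $n_i$ half twists, whose bigons form a chain from one end to the other.
\end{definition}

The \emph{nerve} of $D$ is the dual graph of $D$ together with, for each vertex of $D$, an edge joining its two side faces. It cuts the sphere into triangles. We always assume that the nerve has no loops or multiple edges. By the Koebe--Andreev--Thurston theorem, it is then the tangency graph of a packing of round discs, one for each face of $D$, which is unique up to M\"obius transformations. Each edge of $D$ gives a point of tangency.

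\begin{definition}[Balanced diagrams]\label{balanced}
The diagram $D$ is \emph{balanced} if it has an edge $e$ with the following property. When the point of tangency given by $e$ is sent to $\infty$, the Euclidean curvatures of the discs satisfy
$$K_g\leqslant 2(K_f+K_{f'})$$
at every vertex of $D$, where $f$ and $f'$ are the side faces and $g$ is either end face.
\end{definition}

\subsection{Asymptotics of Kashaev invariants}

Our main result is the following.

\begin{theorem}\label{main}
Let $D$ be a balanced twist diagram. There is an $n_0=n_0(D)$ such that, if $|n_i|\geqslant n_0$ for all $i$, then $L=L(D,\boldsymbol n)$ is hyperbolic and, as $N\to\infty$,
$$|\langle L\rangle_N|=c(L)\,N^{\frac32}\,e^{\frac{N}{2\pi}\Vol(S^3\setminus L)}\Big(1+O\Big(\frac1N\Big)\Big)$$
for a constant $c(L)>0$. In particular, Conjecture \ref{conj} holds for $L$.
\end{theorem}

The signs and parities of the $n_i$ are arbitrary, so $L$ need not be alternating. In Subsection \ref{packing} we check the hypothesis for two families.

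\begin{theorem}\label{examples}
The following twist diagrams are balanced.
\begin{enumerate}[(1)]
\item Take any connected link projection $\Gamma$ in which the four faces at each crossing are distinct and no two faces share more than one edge. Replace each crossing by a row of three or more vertices, all having the same two opposite faces of that crossing as their ends.
\item For all sufficiently large $k$, the projection of the closed $3$-braid $(\sigma_1\sigma_2^{-1})^k$, with the corners of the two $k$-gons taken as ends.
\end{enumerate}
\end{theorem}

In (1), $\Gamma$ can be any basic polyhedron of Conway. If $\Gamma$ is a knot projection, all rows have three vertices and all $n_i$ are odd, then $L(D,\boldsymbol n)$ is a knot. In (2) the twist regions sit directly at the vertices of a basic polyhedron.

\subsection{Method and limitations}

We write $\langle L\rangle_N$ as a sum over integer angles, which add up to $N-1$ around each vertex and each bounded face. This rule is familiar from Kashaev's $R$-matrix \cite{K1} and Yokota's work \cite{Y}. In these coordinates the Casimir operator of a twist region is a triangular matrix, and its resolvent is a sum of products of double sine functions (Proposition \ref{resolvent}). The exponent is the circle pattern functional of Rivin \cite{R1} and Bobenko--Springborn \cite{BS}, whose appearance in a quantum model goes back to \cite{BMS}; see also \cite{CGV} for a volume conjecture for polyhedra. The Casimir eigenvalue is unchanged by the reflection of the color, so the large Fourier coefficient met in \cite{MWYY,MWY} never appears.

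We do not prove Conjecture \ref{conj} for all highly twisted links. The functional is not concave on the whole range of summation, and we use Definition \ref{balanced} to locate its maximum (Proposition \ref{max}). This is the only place where the hypothesis is used. The bound $n_0$ depends on $D$, and we do not make it effective.

\section{Twisted links and ideal polyhedra}\label{geometry}

At each vertex of $D$ we call one end the top. This determines the bottom, left and right corners.

\subsection{Circle packings}\label{packing}

A \emph{half} of a vertex consists of one end face $g$, the left face $f$ and the right face $f'$. The halves are the triangles of the nerve. Given a half, apply a M\"obius transformation, followed by a reflection if necessary, so that
$$f=\{\im z\leqslant0\},\qquad f'=\{\im z\geqslant1\},\qquad g=\{|z-\tfrac{\ii}2|\leqslant\tfrac12\},$$
and the other end disc is $g+w$ with $w\geqslant1$. We call $w$ the \emph{width} of the vertex. All remaining discs lie between $g$ and $g+w$.

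Fix an edge $e$ of $D$, and let $p=X+\ii Y$ be its point of tangency in these coordinates. Then $0\leqslant X\leqslant w$ and $0\leqslant Y\leqslant 1$. The other half of the vertex has coordinates $w-X$ and $Y$. Put
$$P=X^2-Y(1-Y)\geqslant 0.$$
Inverting in a circle centered at $p$, we find
\begin{equation}\label{curv}
K_g:K_f:K_{f'}=P:Y:(1-Y).
\end{equation}
So Definition \ref{balanced} asks that $P\leqslant2$ for every half. Since $P\leqslant w^2$, a diagram whose widths are all at most $\sqrt2$ is balanced.

\begin{proof}[Proof of Theorem \ref{examples}]
In both cases the nerve has no loops or multiple edges, and we show that $w\leqslant\sqrt2$ at every vertex. Note that the inversive distance between the two end circles is $I=2w^2-1$.

For (1), a row of $k\geqslant3$ vertices gives a chain of $k+1$ discs, each tangent to both end discs. If the end discs are tangent, then $w=1$. Otherwise make the end circles concentric, with radii $R_1<R_2$. Each disc of the chain then subtends an angle $2\gamma$ at the center, where $\sin\gamma=(R_2-R_1)/(R_2+R_1)$ and $\gamma\leqslant\pi/(k+1)$. As $I=(R_1^2+R_2^2)/(2R_1R_2)$, we get $w=1/\cos\gamma\leqslant\sqrt2$.

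For (2), the packing consists of two concentric discs and two rings of $k$ congruent discs, and all vertices have the same width. The ends of a vertex are one of the concentric discs and a disc of the ring not adjacent to it. As $k\to\infty$, the rescaled packing converges to two rows of the hexagonal packing between two parallel lines. Hence $I\to1+\sqrt3<3$.
\end{proof}

\subsection{The volume functional}

From now on $D$ is balanced, and $e$ is as in Definition \ref{balanced}. The two faces adjacent to $e$ are called \emph{unbounded}, and the other $t$ faces are \emph{bounded}. A \emph{kite} is a half together with one of its three faces. It is \emph{frozen} if this face is unbounded. A half with two frozen kites is \emph{degenerate}. The degenerate halves are those with $X=0$. There are exactly two of them, and they belong to different vertices. Since the nerve is $3$-connected, the halves and the bounded faces are the nodes of a connected bipartite graph whose edges are the unfrozen kites.

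Let $\mathcal A$ be the polytope of assignments of nonnegative angles to the kites such that
\begin{enumerate}[(a)]
\item the six angles at each vertex of $D$ add up to $\pi$,
\item the angles at each bounded face add up to $\pi$, and
\item the frozen kites have angle $0$.
\end{enumerate}
For a given half, we write $\theta,\varphi,\psi$ for the angles of the kites at $g,f,f'$, and put
$$\kappa=\theta+\varphi+\psi,\qquad\sigma=\pi-\kappa.$$
Passing to the other half of the vertex exchanges $\kappa$ and $\sigma$.

Send $p$ to $\infty$. Each kite determines the arc of its circle that bounds the interstice of its half. Assigning to the kite half the central angle of this arc gives a point $\boldsymbol\alpha^*\in\mathcal A$. For a nondegenerate half,
$$\varphi^*=\arctan\frac YX,\qquad\psi^*=\arctan\frac{1-Y}X,\qquad\kappa^*=\sigma^*=\frac\pi2.$$
In a degenerate half the only unfrozen angle equals $\frac\pi2$. All unfrozen angles of $\boldsymbol\alpha^*$ are positive.

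Let $\Lambda(y)=-\int_0^y\log|2\sin u|\,du$ be the Lobachevsky function, and let
$$T(A,B)=\Lambda(A)+\Lambda(B)-\Lambda(A+B).$$
On the triangle $\{A,B\geqslant0,\ A+B\leqslant\pi\}$, this is the volume of the ideal tetrahedron with angles $A$, $B$ and $\pi-A-B$. There it is concave, with negative definite Hessian in the interior, and $0\leqslant T\leqslant3\Lambda(\frac\pi3)<1.02$. We have $\Lambda(y)=y(1-\log2y)+\int_0^y\log\frac{u}{\sin u}du$, and the last integral is nonnegative and superadditive on $[0,\pi]$. Therefore, on the same triangle and for all $Y\in[0,1]$,
\begin{equation}\label{gibbs}
T(A,B)\leqslant(A+B)\log(A+B)-A\log A-B\log B\leqslant-A\log Y-B\log(1-Y).
\end{equation}

For a half, define
\begin{equation}\label{U}
\begin{split}
U&=T(\theta,\sigma)+T(\varphi,\psi)+T(\theta+\varphi,\theta+\psi)\\
&=\big(\Lambda(\theta)+\Lambda(\sigma-\theta)\big)+\big(\Lambda(\varphi)+\Lambda(\kappa-\varphi)\big)+\big(\Lambda(\psi)+\Lambda(\kappa-\psi)\big)+\Lambda(\sigma),
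\end{split}
\end{equation}
and let $\Phi:\mathcal A\to\mathbb R$ be the sum of $U$ over all halves. The last terms $\Lambda(\sigma)$ cancel in this sum. Put $V_0=\Phi(\boldsymbol\alpha^*)$.

\begin{proposition}\label{max}
The point $\boldsymbol\alpha^*$ is the unique maximum point of $\Phi$ on $\mathcal A$, and the Hessian of $\Phi$ at $\boldsymbol\alpha^*$ is negative definite.
\end{proposition}

\begin{proof}
For each half, let
$$\overline U=U+\theta\log P+\varphi\log Y+\psi\log(1-Y),$$
where the terms of frozen kites are omitted. By (\ref{curv}) and conditions (a) and (b), the sum of the added terms over all halves is constant on $\mathcal A$. For a degenerate half, $\overline U=0$, and its angle is determined by the other half of its vertex. So it suffices to show, for a nondegenerate half, that $\overline U$ has a unique and nondegenerate maximum at $(\theta^*,\varphi^*,\psi^*,\sigma^*)$ on the simplex $\theta+\varphi+\psi+\sigma=\pi$, with frozen angles kept at $0$.

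\emph{The region $\theta\leqslant\sigma$.} Here all three terms in the first line of (\ref{U}) are concave. At most one angle is frozen, so the sum of the first two terms has negative definite Hessian at our point. The triangle with vertices $0,\ii,p$ has angles $\theta^*+\psi^*$, $\theta^*+\varphi^*$ and $\varphi^*+\psi^*$. Write $U=\Lambda(\theta)+\Lambda(\varphi)+\Lambda(\psi)+\Lambda(\sigma)+T(\theta+\varphi,\theta+\psi)$. By the sine law, its partial derivatives at our point are
\begin{align*}
\partial_\theta U&=-\log\big(2|p||p-\ii|\cos(\varphi^*+\psi^*)\big)=-\log 2P,&\partial_\sigma U&=-\log2,\\
\partial_\varphi U&=-\log\big(2|p|\sin\varphi^*\big)=-\log2Y,&\partial_\psi U&=-\log2(1-Y).
\end{align*}
So the point is critical for $\overline U$ on the simplex, and it is the unique maximum point in this region. Call the maximum $\mathsf M$.

\emph{The region $\theta>\sigma$.} Here $P>0$, and
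$$T(\theta+\varphi,\theta+\psi)=-T(\sigma+\varphi,\sigma+\psi)\leqslant0.$$
Suppose $P\leqslant1$. Exchanging $\theta$ and $\sigma$ moves us to the first region and increases $\overline U$ by at least $2T(\sigma+\varphi,\sigma+\psi)$. This quantity is positive if the new point is the maximum point. Hence $\overline U<\mathsf M$.

Suppose $1\leqslant P\leqslant2$. By (\ref{gibbs}),
$$\overline U\leqslant T(\theta,\sigma)+\theta\log P.$$
For $P=1$ the right hand side is less than $1.02$. For $P=2$ it is at most $\pi\log2<2.18$, because $T(\theta,\sigma)=T(\sigma,\pi-\theta-\sigma)\leqslant(\pi-\theta)\log2$ by (\ref{gibbs}). To bound $\mathsf M$ from below, take
$$\theta=\frac\pi4,\qquad\sigma=\frac\pi2,\qquad\varphi=\frac{\pi Y}4,\qquad\psi=\frac{\pi(1-Y)}4.$$
Concavity gives $T(\theta+\varphi,\theta+\psi)\geqslant T(\frac\pi4,\frac\pi2)=2\Lambda(\frac\pi4)$. Using also $\Lambda(y)\geqslant y(1-\log2y)$ and $\Lambda(\frac\pi4)=0.4579\ldots$, we get
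$$\mathsf M\geqslant3\Lambda\Big(\frac\pi4\Big)+\frac\pi4\Big(1-\log\frac\pi2\Big)+\frac\pi4\log P>1.80+\frac\pi4\log P.$$
The last expression equals $1.80$ at $P=1$ and exceeds $2.34$ at $P=2$. Both bounds are affine in $\log P$, so $\overline U<\mathsf M$ for all $P\in[1,2]$.
\end{proof}

\begin{remark}
The inequality $\overline U\leqslant\mathsf M$ fails for large $P$. For $Y=0$ the value at $\theta=\pi$ is $\pi\log P$, whereas $\mathsf M$ grows like $\frac\pi2\log P$.
\end{remark}

\subsection{Dehn filling}

Let $x_i=\kappa-\sigma$, computed in the top half of the $i$-th vertex, and $\boldsymbol x=(x_1,\dots,x_t)$. Because the graph of unfrozen kites is connected, $\boldsymbol x$ is a submersion on the affine span of $\mathcal A$. In the second line of (\ref{U}), each argument of $\Lambda$ either vanishes identically on $\mathcal A$ or lies in $(0,\pi)$ at $\boldsymbol\alpha^*$. So $\Phi$ extends holomorphically to a complex neighborhood of $\boldsymbol\alpha^*$.

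For small $\boldsymbol x\in\mathbb C^t$, let $V(\boldsymbol x)$ be the value of $\Phi$ at its critical point near $\boldsymbol\alpha^*$ on the slice with this value of $\boldsymbol x$. By Proposition \ref{max}, $V$ is holomorphic and real for real $\boldsymbol x$, and it has a nondegenerate maximum $V(\boldsymbol 0)=V_0$ on the real points. Define
\begin{equation}\label{Psi}
\Psi_{\boldsymbol n}(\boldsymbol x)=V(\boldsymbol x)+\sum_{i=1}^t\Big(\frac{\ii n_ix_i^2}4+\ii\pi x_i\Big).
\end{equation}

\begin{proposition}\label{critical}
If all $|n_i|$ are sufficiently large, then $L=L(D,\boldsymbol n)$ is hyperbolic, and $\Psi_{\boldsymbol n}$ has a critical point $\boldsymbol x^*$ with
$$x_i^*=O(|n_i|^{-1}),\qquad0<\im x_i^*=O(n_i^{-2}),\qquad2\re\Psi_{\boldsymbol n}(\boldsymbol x^*)=\Vol(S^3\setminus L).$$
\end{proposition}

\begin{proof}
Encircle each twist region by a crossing circle and remove all full twists. Let $M$ be the complement of the resulting link, which has $\varepsilon_i\in\{0,1\}$ half twists at the $i$-th vertex. We recall its geometry from \cite{AT,P}. The circles of the packing, and the circles through the three points of tangency of each half, cut out a right-angled ideal polyhedron $\mathcal P$. Its \emph{white} faces are the faces of $D$, its \emph{shaded} faces are the halves, and its edges are the kites. Double $\mathcal P$ along the white faces. Each half then gives a thrice-punctured sphere. Gluing the two spheres of each vertex, after a half turn if $\varepsilon_i=1$, gives the complete structure on $M$.

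\emph{Step 1. The function $V$ is a volume.} For small real $\boldsymbol x$, Rivin's theorem \cite{R2} deforms $\mathcal P$ to an ideal polyhedron $\mathcal P_{\boldsymbol x}$ with dihedral angle $\sigma$ at the end kite of each half and $\kappa$ at its two side kites. Place the vertex $p$ at $\infty$. Assign to each kite half the angle subtended by its edge at the center of its white circle, and $0$ if it is frozen. If this angle is $y$ and the dihedral angle is $\alpha$, then the corresponding angle at the center of the shaded circle is $\alpha-y$. Going around each circle shows that we obtain a point of the slice of $\mathcal A$ at $\boldsymbol x$.

By the sine law, the derivative of $\Lambda(y)+\Lambda(\alpha-y)$ is the logarithm of the ratio of the two radii, so this point is critical on the slice. By Milnor's formula, the volume of $\mathcal P_{\boldsymbol x}$ is the sum of the terms $\Lambda(y)+\Lambda(\alpha-y)$ over all kites. Hence $V(\boldsymbol x)=\Vol(\mathcal P_{\boldsymbol x})$.

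\emph{Step 2. Holonomies.} Glue two copies of $\mathcal P_{\boldsymbol x}$ in the same pattern as before. Since $\kappa+\sigma=\pi$, the angles around each edge add up to $2\pi$, and we get a hyperbolic structure on $M$. At an ideal vertex coming from an edge of $D$, the link is a trapezoid whose white sides are parallel. So the cusps of the strands stay complete.

At the ideal vertex coming from the $i$-th vertex of $D$, the link is an isosceles trapezoid. Its white sides make the angle $x_i$, and its shaded sides are parallel, of lengths $\ell_i$ at the top and $\ell_i'$ at the bottom. The longitude $\lambda_i$ and the meridian $\mu_i$ of the crossing circle therefore have logarithmic holonomies
$$u_i=2\ii x_i,\qquad v_i=\log\frac{\ell_i}{\ell_i'}+\frac{\varepsilon_i}2u_i.$$
A horocyclic arc of a decorated ideal triangle has length $e^{(d_0-d_1-d_2)/2}$, where $d_0$ is the length of the opposite edge and $d_1,d_2$ are those of the adjacent edges. Thus the Schl\"afli formula gives $2\partial_iV=\log(\ell_i/\ell_i')$. By \cite{NZ}, the deformations of $M$ with complete strand cusps are parametrized by the $u_i$, and the $v_i$ are holomorphic functions of them. Hence
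\begin{equation}\label{hol}
u_i=2\ii x_i,\qquad v_i=2\partial_iV+\ii\varepsilon_ix_i
\end{equation}
for all small complex $\boldsymbol x$.

\emph{Step 3. The critical point.} If $\boldsymbol x$ is real and $x_i=0$, the trapezoid is a rectangle and $\partial_iV=0$. So $\partial_iV=-x_i\tau_i(\boldsymbol x)$ with $\tau_i$ holomorphic, and $\tau_i(\boldsymbol 0)>0$. The critical point equations read
$$x_i=\frac{\ii\pi}{\tau_i(\boldsymbol x)-\ii n_i/2}.$$
For large $|n_i|$, the contraction principle gives a small solution $\boldsymbol x^*$, and the stated estimates follow from this formula. By (\ref{hol}), the equations say that
$$v_i+\frac{n_i-\varepsilon_i}2u_i=-2\pi\ii.$$
These are the equations of the Dehn filling that restores the full twists. The local picture is the same at all vertices, so the only ambiguity is a simultaneous change of sign of all the $n_i$. This replaces $L$ by its mirror image and does not affect the volume. By Thurston's Dehn filling theorem \cite{T}, $L$ is hyperbolic.

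Finally, the Neumann--Zagier formula \cite{NZ} expresses the volume as
$$\Vol(M)+\frac14\im\sum_i\Big(u_i\overline{v_i}+\int(v_i\,du_i-u_i\,dv_i)\Big),$$
where the integral starts at the complete structure. The sign is the one for which the volume decreases away from the complete structure. By (\ref{hol}) and $\Vol(M)=2V_0$, this equals
$$2\re V+2\sum_i\im x_i\,\im\partial_iV.$$
At $\boldsymbol x^*$ we have $\im\partial_iV=-\frac{n_i}2\re x_i-\pi$, and the expression becomes $2\re\Psi_{\boldsymbol n}(\boldsymbol x^*)$.
\end{proof}

\section{Asymptotics of Kashaev invariants}

We use the notation
$$\{y\}=2\sin(hy),\qquad\{y\}_m=\{y\}\{y-1\}\cdots\{y-m+1\},\qquad\{m\}!=\{m\}_m.$$
Note that $\{N-y\}=\{y\}$ and $\{N-1\}!=N$.

\subsection{A state sum over angles}

A \emph{network} is a connected planar $(1,1)$-tangle diagram with $4$-valent vertices, of the following kind. Each edge carries the projector on $N-1$ strands. Each vertex is filled by disjoint arcs, of which $m_c$ run through the corner $c$, so that $m_c+m_{c'}=N-1$ for adjacent corners. A \emph{labeling} assigns an integer $j_c\geqslant0$ to each corner, with sum $N-1$ around each vertex, sum $N-1$ around each bounded face, and sum $0$ around each of the two unbounded faces.

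\begin{lemma}\label{flow}
The scalar by which a network acts is
$$\sum_{\text{labelings}}\ \prod_{\text{vertices }v}\ \frac1{N^2}\prod_{c\in v}\{j_c+m_c\}_{m_c}.$$
\end{lemma}

\begin{proof}
The loop value is $-2\cos h=2\cos(\pi-h)$. We use the spin representation of the Temperley--Lieb category, in which one sums over orientations of the strands, and an oriented arc that turns through the angle $\alpha$ has weight $e^{\ii(\pi-h)\alpha/2\pi}$.

The projector has the following standard form; see \cite{FK}. Looking out of its box, give the strands the positions $p=-(\frac N2-1),\dots,\frac N2-1$ from left to right. A strand contributes $e^{\ii hp/2}$ if it points out of the box and $e^{-\ii hp/2}$ if it points in. The net fluxes $m$ and $m'$ through the two sides must agree, and one divides by a quantum binomial coefficient $\{N-1\}_k/\{k\}!$. At our root of unity, all these coefficients equal $1$. Moreover, for any real $y_0$, the condition $m=m'$ is imposed by
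$$\frac1N\sum_{y\in y_0+\mathbb Z/N\mathbb Z}e^{\ii hy(m-m')}.$$
So the projector is $\frac1N\sum_y|y\rangle\langle y|$, where $|y\rangle$ and $\langle y|$ are tensor products over the strands, and $\langle y|y\rangle=N$.

Insert this expression on each internal edge, with a variable $y_e$. Put $\langle y|$ and $|y\rangle$, with one fixed $y$, at the two open ends, and divide by $N$. If there are $\mathsf v$ vertices, the total prefactor is $N^{-2\mathsf v}$.

Consider the $d$-th arc of a corner $c$, counted from its face, and orient it with the face on its left. Its weight is $e^{\ii(hj_c-\pi/2+hd)}$, where
$$hj_c=\frac{(\pi-h)\alpha_c}{2\pi}\pm hy_e\pm hy_{e'}.$$
Here $\alpha_c$ is the turning angle of the arc, and $e,e'$ are the edges that it joins. Adding the opposite orientation gives $\{j_c+d\}$. So the corner has weight $\{j_c+m_c\}_{m_c}$.

The terms $\pm y_e$ cancel around each vertex and each face. The turning angles add up to $2\pi$ around each vertex and each bounded face, and to $0$ around each unbounded face. Thus the real numbers $j_c$ satisfy the sum rules of a labeling. Regard the corners as the edges of the planar graph joining the vertices to the faces. Changing $y_e$ changes $j$ by a multiple of the quadrilateral around $e$, and these quadrilaterals form an integral basis of the cycles of that graph. We may therefore choose the offsets $y_0$ so that the $j_c$ are integers. The sum then runs over all solutions of the sum rules modulo $N$, and each term depends only on the residues of the $j_c$.

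A term is nonzero only if each residue lies in $[0,N-1-m_c]$. Around a vertex, these residues add up to at most $2N-2$, hence to exactly $N-1$. Around a bounded face they add up to at least $N-1$. There are as many bounded faces as vertices, so equality holds for every bounded face, and the residues in the unbounded faces vanish. The nonzero terms thus come from labelings.
\end{proof}

\subsection{The Casimir operator and its resolvent}

Let $B$ be the vertex with one arc in each end corner and $N-2$ arcs in each side corner. It is an endomorphism of two parallel edges. For a moment let $h$ be generic, and keep $N-1$ strands on each edge. The two edges decompose into channels of color $2\nu$, for $0\leqslant\nu\leqslant N-1$. Put
\begin{equation}\label{xnu}
x=h(2\nu+1)-\pi,\qquad c_\nu=2\cos h(2\nu+1)=-2\cos x.
\end{equation}
By the recoupling formulae \cite{KL}, $B$ acts on the channel $\nu$ by $-\{N-1-\nu\}\{N+\nu\}/\{N-1\}^2$. So the \emph{Casimir operator}
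$$C=c_{N-1}-\{N-1\}^2B$$
acts by $c_\nu$. A half twist, of the handedness that we call positive, acts by $(-1)^\nu e^{\ii h\nu(\nu+1)}$ times a constant of modulus one. This is $e^{\ii x^2/4h}$ times another such constant.

Define
$$F_n(c)=e^{\ii nx^2/4h},\qquad\text{where }c=-2\cos x\text{ and }|\re x|<\pi.$$
This is a holomorphic function on $\mathbb C\setminus[2,\infty)$. Up to a constant of modulus one, $n$ half twists act by $F_n(C)$. By continuity this remains true at $h=\pi/N$, where $C=c_0-\{1\}^2B$.

Write $j=(j_T,j_B,j_L,j_R)$ for the labels of the top, bottom, left and right corners of a vertex, and put
$$k=j_T,\qquad k'=N-1-j_B=k+j_L+j_R.$$
In Lemma \ref{flow}, the identity has weight $1$ if $j_L=j_R=0$ and weight $0$ otherwise. The vertex $\{1\}^2B$ has weight $\{k+1\}\{k'\}$ if $j_L,j_R\in\{0,1\}$ and weight $0$ otherwise. When two vertices are stacked, the sum rule for the bigon between them identifies $k'$ of the upper one with $k$ of the lower one, and the side labels add.

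So $C$ is represented by the upper triangular $N\times N$ matrix
\begin{equation}\label{matrix}
\mathsf C_{k,k'}=c_0\delta_{k,k'}-\{k+1\}\{k'\}\sum_{\substack{r,s\in\{0,1\}\\r+s=k'-k}}u^rv^s,
\end{equation}
whose diagonal entries are the $c_k$. Here $u$ and $v$ are auxiliary variables. For a function $F$, let $F(\mathsf C)(j)$ denote the coefficient of $u^{j_L}v^{j_R}$ in $F(\mathsf C)_{k,k'}$. Cut $L=L(D,\boldsymbol n)$ open at the edge $e$. Since $F_{n_i}(C)$ is a polynomial in $C$, Lemma \ref{flow} gives
\begin{equation}\label{statesum}
|\langle L\rangle_N|=\bigg|\sum_{\boldsymbol j}\prod_{i=1}^tF_{n_i}(\mathsf C)(j^{(i)})\bigg|,
\end{equation}
where $\boldsymbol j=(j^{(1)},\dots,j^{(t)})$ runs over the labelings of $D$.

Let $G_j(c)=(c-\mathsf C)^{-1}(j)$ be the resolvent, and put
$$E(\nu;r,s)=\frac{\{\nu\}_{r+s}\{\nu\}_r\{\nu\}_s}{\{2\nu\}_{r+s}\{r\}!\{s\}!}.$$

\begin{lemma}\label{spectral}
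Define $\mathsf C$ by (\ref{matrix}) for a generic complex $h$. Then
$$G_j(c)=\sum_{\nu=k}^{k'}\frac1{c-c_\nu}\sum E(\nu;r,s)\,E(-1-\nu;r',s'),$$
where the inner sum is over the nonnegative integers with $r+s=\nu-k$, $r+r'=j_L$ and $s+s'=j_R$.
\end{lemma}

\begin{proof}
We claim that the vector with entries $\sum_{r+s=\nu-k}E(\nu;r,s)u^rv^s$ is a right eigenvector with eigenvalue $c_\nu$. We have $c_k-c_\nu=\{\nu-k\}\{\nu+k+1\}$. Compare the coefficients of $u^rv^s$, divide by $E(\nu;r,s)$, and put $m=k+1$. The claim becomes
$$\{r+s\}\{m+r\}\{m+s\}=\{m\}\big(\{r\}\{m+r\}+\{s\}\{m+s\}\big)+\{2m+r+s\}\{r\}\{s\},$$
which is checked on the coefficients of $1$ and $e^{\pm2\ii hm}$. This identity holds for all complex $m$. The expression (\ref{matrix}) is unchanged by $(k,k')\mapsto(-1-k',-1-k)$, and $c_\nu$ is unchanged by $\nu\mapsto-1-\nu$. So the vector with entries $\sum_{r'+s'=k'-\nu}E(-1-\nu;r',s')u^{r'}v^{s'}$ is a left eigenvector with the same eigenvalue. The two vectors overlap only in the $\nu$-th entry, where both equal $1$. The lemma is the spectral decomposition of $\mathsf C$.
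\end{proof}

At $h=\pi/N$ we extend the factorial to complex arguments. Let $b=N^{-1/2}$, let $S_b$ be the double sine function as in \cite{LMSWY2}, and put $\{y\}!=b^{-1}S_b(b(y+1))$. The functional equations of $S_b$ give
\begin{equation}\label{FE}
\{y+1\}!=\{y+1\}\{y\}!,\qquad\{y\}!\{N-1-y\}!=N,\qquad\{y\}!\{-1-y\}!=\frac N{2\sin\pi(y+1)}.
\end{equation}
The function $1/\{y\}!$ is holomorphic for $\re y<N$. Write
$$\Omega(\nu;y)=\frac1{\{y\}!\{\nu-y\}!}.$$

\begin{proposition}\label{resolvent}
Let $h=\pi/N$, let $\nu$ be complex with $-1<\re\nu<N$, and put $\nu'=N-1-\nu$. If $j_L\leqslant j_R$, then
$$G_j(c_\nu)=\frac{(-1)^{N+1}N^5}{4\sin^2\pi\nu}\sum_{r=0}^{j_L}\Omega(\nu';j_T)\,\Omega(\nu;r)\,\Omega(\nu;s)\,\Omega(\nu;j_B)\,\Omega(\nu';r')\,\Omega(\nu';s'),$$
where $s=\nu-j_T-r$, $r'=j_L-r$ and $s'=j_R-s$. If $j_R\leqslant j_L$, the same holds with left and right exchanged.
\end{proposition}

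\begin{proof}
First let $h$ be generic, and write $G_j(c)=W(c)/\prod_{i=k}^{k'}(c-c_i)$. The coefficient $\mathsf C^m(j)$ vanishes for $m<j_R$, so $G_j(c)=O(c^{-j_R-1})$ at infinity. Hence $W$ is a polynomial of degree at most $j_L$. For an integer $\nu\in[k,k']$,
$$\prod_{i\neq\nu}(c_\nu-c_i)=(-1)^{\nu-k}\{\nu-k\}!\{k'-\nu\}!\,\frac{\{\nu+k'+1\}!}{\{\nu+k\}!\{2\nu+1\}}.$$
Multiplying this by the residue in Lemma \ref{spectral}, we get
\begin{equation}\label{W}
W(c_\nu)=(-1)^{k'-k}\frac{\{k'\}!}{\{k\}!}\sum_{r+r'=j_L}\frac{\{\nu\}_r\{\nu-k\}_r\{\nu+r'\}_{r'}\{k'-\nu\}_{r'}\{k'-r'\}!}{\{r\}!\{r'\}!\{k+r\}!}.
\end{equation}
Both sides are Laurent polynomials in $e^{2\ii h\nu}$ with exponents in $[-j_L,j_L]$. They agree at $k'-k+1\geqslant2j_L+1$ points, hence for all $\nu$. By continuity, (\ref{W}) also holds at $h=\pi/N$.

There $c_\nu-c_i=\{i-\nu\}\{\nu'-i\}$, and (\ref{FE}) gives
$$\prod_{i=k}^{k'}(c_\nu-c_i)=(-1)^{k'-k+N+1}\,\frac{4\sin^2\pi\nu}{N^2}\,\{\nu-k\}!\{k'-\nu\}!\{\nu'-j_T\}!\{\nu-j_B\}!.$$
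In (\ref{W}), write $\{y\}_m=\{y\}!/\{y-m\}!$ and $k+r=\nu-s$, and substitute
$$\{k'\}!=\frac N{\{j_B\}!},\qquad\{\nu+r'\}!=\frac N{\{\nu'-r'\}!},\qquad\{k'-r'\}!=\frac N{\{\nu'-s'\}!}.$$
Dividing by the product above gives the formula.
\end{proof}

The six factors $\Omega$ correspond to the six kites of the vertex. The top half has angles close to $hj_T,hr,hs$, and the bottom half has angles close to $hj_B,hr',hs'$.

\subsection{Estimates of the state sum}

We need three estimates for the factorial. Locally uniformly in the strip $0<\re(hy)<\pi$, and with $\Lambda$ continued analytically, we have \cite[Proposition 2.15]{MWYY}
\begin{equation}\label{F1}
\{y\}!=\sqrt N\exp\Big(-\frac1h\Lambda\big(h(y+\tfrac12)\big)+O(h)\Big).
\end{equation}
For integers $0\leqslant m<N$, we have uniformly \cite{GL}
\begin{equation}\label{F2}
\log\{m\}!=-\frac1h\Lambda(hm)+O(\log N).
\end{equation}
Finally, let $\epsilon>0$, and let $\re(hy)$ range over a compact subset of $(-\pi,\pi)$. If $|\im(hy)|$ is small enough and $N$ is large, then
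\begin{equation}\label{F3}
\Big|\frac1{\{y\}!}\Big|\leqslant\exp\Big(\frac{\Lambda(\re hy)+\epsilon}h\Big).
\end{equation}
This follows from (\ref{F1}) by shifting $y$ into the strip with the first equation of (\ref{FE}), and bounding the logarithm of the resulting product of sines by a Riemann sum.

We also use the following form of the saddle point approximation.

\begin{lemma}\label{laplace}
Let $\phi_0$ be holomorphic near a closed box in $\mathbb R^d$ and real on it, with a unique maximum on the box, at a nondegenerate interior point. There is an $\eta>0$ with the following property. Let $\phi$ be holomorphic and sufficiently close to $\phi_0$ on a fixed complex neighborhood of the box, and let $a_h=a+O(h)$ be holomorphic there, with $a$ nowhere zero. Then the integral of $a_he^{\phi/h}$ over the box, and $h^d$ times its sum over any translate of $h\mathbb Z^d$ in the box, differ by $O(e^{(\max\phi_0-\eta)/h})$. Both are equal to
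$$h^{\frac d2}\big(\mathsf A+O(h)\big)e^{\phi(z_\phi)/h}+O\big(e^{(\max\phi_0-\eta)/h}\big),$$
where $z_\phi$ is the critical point of $\phi$ near the maximum point, and $\mathsf A\neq0$ depends holomorphically on $\phi$ and $a$.
\end{lemma}

\begin{proof}
In one variable at a time, write the sum as a contour integral against a cotangent, around a rectangle of height $2\epsilon$. The vertical sides lie near the boundary of the box, where $\re\phi$ is below the maximum by a definite amount. On the horizontal sides, the cotangent is constant up to $O(e^{-2\pi\epsilon/h})$, while $\re\phi_0\leqslant\max\phi_0+O(\epsilon^2)$. For small $\epsilon$, this proves the first assertion. The second is the usual saddle point approximation.
\end{proof}

Adding the two side angles of $\boldsymbol\alpha^*$ at each left and right corner gives a real labeling $\boldsymbol j^*$ with sums $\pi$. The labelings of $D$ lie in a translate of a fixed lattice. Choose a basis of this lattice, and let $\mathcal B_\rho$ be the set of labelings for which $\frac\pi{N-1}\boldsymbol j$ lies in the box of radius $\rho$ around $\boldsymbol j^*$. With $\nu_i$ and $x_i$ related by (\ref{xnu}), put
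$$Z(\boldsymbol x)=\sum_{\boldsymbol j\in\mathcal B_\rho}\ \prod_{i=1}^t(-1)^{N+1}\,4\sin^2(\pi\nu_i)\,G_{j^{(i)}}(c_{\nu_i}).$$

\begin{proposition}\label{local}
There are $\rho,\delta,\eta>0$, depending only on $D$, and a nowhere zero holomorphic function $\mathsf A(\boldsymbol x)$, such that uniformly for complex $\boldsymbol x$ with $|x_i|\leqslant3\delta$,
$$Z(\boldsymbol x)=N^{\frac{t+3}2}\big(\mathsf A(\boldsymbol x)+O(h)\big)e^{V(\boldsymbol x)/h}+O\big(e^{(V_0-\eta)/h}\big).$$
The same holds, with a smaller $\eta$, if $\delta$ is decreased.
\end{proposition}

\begin{proof}
Consider one vertex, with $j_L\leqslant j_R$, and apply Proposition \ref{resolvent}. If the left face is unbounded, the sum has a single term. Otherwise we first show that it is concentrated near $hr=\varphi^*$.

By (\ref{F3}) and continuity, it is enough to examine the exponent at $\boldsymbol j^*$ and $x=0$, where we may assume $j_L^*\leqslant j_R^*$. Put
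$$\gamma=\frac\pi2-j_T^*,\qquad\gamma'=\frac\pi2-j_B^*,\qquad\beta(y)=\Lambda(y)+\Lambda\Big(\frac\pi2-y\Big),\qquad\beta_\gamma(y)=\beta(y)+\beta(\gamma-y).$$
Up to a constant, the exponent is $\beta_\gamma(\varphi)+\beta_{\gamma'}(\varphi')$, where $\varphi,\varphi'\geqslant0$ and $\varphi+\varphi'=j_L^*\leqslant\frac{\gamma+\gamma'}2$. The range $\varphi\leqslant\gamma$, $\varphi'\leqslant\gamma'$ corresponds to a segment in $\mathcal A$. By Proposition \ref{max}, the exponent has a unique maximum on it, at $\varphi^*$.

Since $\beta'(y)=\log|\cot y|$, the derivative of $\beta_\gamma(y)$ has the sign of $-\sin(2y-\gamma)$. If $\varphi\geqslant\gamma$, then $\varphi'<\gamma'/2$, and so the exponent decreases with $\varphi$. The case $\varphi'\geqslant\gamma'$ is symmetric. Therefore the terms outside any fixed neighborhood of $\varphi^*$ are exponentially smaller than the maximum, once $\rho$ and $\delta$ are small.

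Inside a small neighborhood of $\varphi^*$ we use (\ref{F1}) and Lemma \ref{laplace} to replace the sum over $r$ by an integral. The case $j_R\leqslant j_L$ leads to the same integral, after the change of variables $r+s=\nu-j_T$, up to exponentially small contributions from the endpoints. Thus the summand is now holomorphic in $\boldsymbol j$. We fix $\rho$ small enough that the errors, multiplied by the factors from the other vertices, are $O(e^{(V_0-\eta)/h})$ for some $\eta>0$. We then take $\delta$ small relative to $\rho$, and apply Lemma \ref{laplace} to the sum over $\boldsymbol j$ and to the total integral.

The variables of integration are affine coordinates on the slice at $\boldsymbol x$. By (\ref{F1}) and the second line of (\ref{U}), the exponent is $\Phi$, and the shifts of order $h$ in the arguments contribute a nonzero amplitude. The critical value is $V(\boldsymbol x)$.

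It remains to count the powers of $N$. Let $z$ be the number of frozen kites. The slice has dimension $d=(6t-z)-(3t-1)$. Of the $12t$ factorials, exactly $z+2$ have argument identically zero: one for each frozen kite, and one more for each degenerate half. Each of the others contributes $N^{-1/2}$ by (\ref{F1}). The total power is
$$5t-\frac{12t-z-2}2+\frac d2=\frac{t+3}2.\qedhere$$
\end{proof}

Choose $\delta_N\in[\delta,\delta+2h]$ with $N(\delta_N+\pi)\in2\pi\mathbb Z$. Call an eigenvalue $c_\nu$, with $\nu$ an integer, \emph{central} if $|x|<\delta_N$ in (\ref{xnu}). In the formula
$$F_n(\mathsf C)(j)=\frac1{2\pi\ii}\oint F_n(c)G_j(c)\,dc,$$
let $R_n(j)$ be the contribution of the central eigenvalues, and $R_n'(j)$ that of the others.

\begin{proposition}\label{global}
There is an $\eta>0$, independent of $\boldsymbol n$, such that
$$\sum_{\boldsymbol j}\prod_{i=1}^tF_{n_i}(\mathsf C)(j^{(i)})=\sum_{\boldsymbol j\in\mathcal B_\rho}\prod_{i=1}^tR_{n_i}(j^{(i)})+O\big(e^{(V_0-\eta)/h}\big).$$
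\end{proposition}

\begin{proof}
At $h=\pi/N$ the eigenvalues $c_\nu$ and $c_{N-1-\nu}$ coincide, so we cannot use Lemma \ref{spectral} directly. Fix $j$, and replace $h$ by a complex parameter $h'$ in (\ref{matrix}) and in $F_n$. For $|h'-h|\leqslant N^{-3}$, the two groups of eigenvalues stay disjoint and stay away from $[2,\infty)$. So $R_n(j)$ and $R_n'(j)$ are holomorphic in $h'$, and it suffices to bound them on the circle $|h'-h|=N^{-3}$.

On this circle Lemma \ref{spectral} applies, and $F_n(c_\nu)$ is bounded. For integers $0<|m|<2N$ with $|m|\neq N$, the number $\{m\}$ changes by a factor $1+O(N^{-1})$, while $|\{N\}|$ is comparable to $N^{-2}$. We have
$$E(\nu;r,s)=\frac{(\{\nu\}!)^3\{\nu+k\}!}{\{2\nu\}!\{k\}!\{r\}!\{s\}!\{\nu-r\}!\{\nu-s\}!}.$$
By (\ref{F2}) and the periodicity of $\Lambda$,
$$h\log|E(\nu;r,s)|=U-2\Lambda(\kappa)+\Lambda(2\kappa)+O(h\log N),$$
where $(\theta,\varphi,\psi)=\frac\pi{N-1}(j_T,r,s)$. In the same way, $E(-1-\nu;r',s')$ satisfies this estimate with the angles $\frac\pi{N-1}(j_B,r',s')$, for which $\kappa$ is replaced by $\pi-\kappa$. The terms $-2\Lambda(\kappa)+\Lambda(2\kappa)$ cancel in the product.

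Now expand $\prod_i(R_{n_i}+R_{n_i}')$. Each term is bounded by a power of $N$ times $e^{\Phi(\boldsymbol\alpha)/h}$ for some $\boldsymbol\alpha\in\mathcal A$. If $\boldsymbol j\notin\mathcal B_\rho$, or if the term contains a factor $R'_{n_i}$, then $\boldsymbol\alpha$ lies outside a neighborhood of $\boldsymbol\alpha^*$ that depends only on $\rho$ and $\delta$. The number of terms is polynomial in $N$, so the result follows from Proposition \ref{max}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\delta$ as in Proposition \ref{local}, and so small that the real Hessian of $\re V$ is negative definite on the polydisc $|x_i|\leqslant3\delta$. Let $\boldsymbol x^*$ be as in Proposition \ref{critical}, and put $y_i=\im x_i^*>0$. Let $\Gamma_i$ be the polygonal path
$$-\delta_N\ \longrightarrow\ -\delta_N+\ii y_i\ \longrightarrow\ \delta_N+\ii y_i\ \longrightarrow\ \delta_N.$$
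Its image under $c=-2\cos x$ is a simple closed curve that encloses exactly the central eigenvalues. Note that $\sin^2\pi\nu=\cos^2\frac{N(x+\pi)}2$. By (\ref{statesum}) and Proposition \ref{global},
\begin{equation}\label{integral}
|\langle L\rangle_N|=\frac1{\pi^t}\Bigg|\int_{\Gamma_1\times\dots\times\Gamma_t}Z(\boldsymbol x)\prod_{i=1}^t\frac{e^{\ii n_ix_i^2/4h}\sin x_i}{4\cos^2\frac{N(x_i+\pi)}2}\,d\boldsymbol x\Bigg|+O\big(e^{(V_0-\eta)/h}\big).
\end{equation}
Let $\Gamma^*$ be the product of the horizontal sides of the $\Gamma_i$. We will show that, if all $|n_i|$ are large enough, then
\begin{enumerate}[(I)]
\item the error term in (\ref{integral}), the error term of Proposition \ref{local}, and the part of the contour outside $\Gamma^*$ each contribute $O(e^{(\re\Psi_{\boldsymbol n}(\boldsymbol x^*)-\epsilon)/h})$ for some $\epsilon>0$; and
\item the main term of Proposition \ref{local} contributes, on $\Gamma^*$,
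$$N^{\frac32}\big(c+O(h)\big)e^{\Psi_{\boldsymbol n}(\boldsymbol x^*)/h}$$
for some $c\neq0$, up to sign.
\end{enumerate}
Since $h=\pi/N$ and $2\re\Psi_{\boldsymbol n}(\boldsymbol x^*)=\Vol(S^3\setminus L)$, these imply the theorem.

For (I), the cosines in (\ref{integral}) are bounded away from zero on the contour as $N\to\infty$. On the vertical sides this is due to the choice of $\delta_N$. By Proposition \ref{critical},
$$\re\frac{\ii n_ix_i^2}4\leqslant\delta|n_i|y_i=O(|n_i|^{-1})\qquad\text{on }\Gamma_i.$$
If some $x_i$ lies on a vertical side, then $\re V(\boldsymbol x)\leqslant V_0-\eta'+O(\max_iy_i)$, for an $\eta'>0$ that depends only on $D$ and $\delta$. So all the contributions in (I) have exponent at most
$$V_0-\min(\eta,\eta')+O\big(\max_i|n_i|^{-1}\big).$$
On the other hand, $\re\Psi_{\boldsymbol n}(\boldsymbol x^*)=V_0+O(\max_i|n_i|^{-1})$. The constants $\eta$ and $\eta'$ do not depend on $\boldsymbol n$. Thus (I) holds once all $|n_i|$ exceed some $n_0(D)$.

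For (II), fix $\boldsymbol n$. On the horizontal side of $\Gamma_i$,
$$\frac1{4\cos^2\frac{N(x_i+\pi)}2}=(-1)^Ne^{\ii\pi x_i/h}\big(1+O(e^{-Ny_i})\big).$$
So, by (\ref{Psi}), the integrand is
$$\pm N^{\frac{t+3}2}\Big(\mathsf A(\boldsymbol x)\prod_{i=1}^t\sin x_i+O(h)\Big)e^{\Psi_{\boldsymbol n}(\boldsymbol x)/h}.$$
On $\Gamma^*$, the functions $\re\Psi_{\boldsymbol n}$ and $\re V$ differ by an affine function. Hence $\re\Psi_{\boldsymbol n}$ has negative definite Hessian on $\Gamma^*$, and the critical point $\boldsymbol x^*\in\Gamma^*$ is its unique maximum point. In particular, the complex Hessian of $\Psi_{\boldsymbol n}$ at $\boldsymbol x^*$ is nondegenerate. The amplitude does not vanish at $\boldsymbol x^*$, because $\im x_i^*>0$. The saddle point approximation contributes a factor $N^{-t/2}$ and proves (II).
\end{proof}

\end{document}
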